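\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title{Cut Points for Fractional Brownian Motion in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H$. Assume $Hd<2$, so that $B$ has double points. We prove that, as $d\to\infty$, the threshold for the existence of cut points is
\[
2-Hd=(2+o(1))\sqrt{\pi d}\;2^{-d/2}.
\]
Below this value cut points exist, and we find the asymptotic Hausdorff dimension of the cut times. Above it there are none, and just above it the trace of $B$ is homeomorphic to the Menger curve.

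\textbf{Mathematics Subject Classification MSC2020:} 60G22, 60G17, 60J55, 60G55.
\end{abstract}

\section{Introduction}

Let $B=\{B_t,\ t\in\R\}$ be a fractional Brownian motion in $\R^d$ with Hurst parameter $H\in(0,1)$. Its coordinates are independent copies of a continuous centered Gaussian process $\beta$ with
\[
\E[\beta_s\beta_t]=\tfrac12\left(|s|^{2H}+|t|^{2H}-|t-s|^{2H}\right).
\]
A time $t\in(0,1)$ is a \emph{cut time} on $[0,1]$, and $B_t$ is a \emph{cut point}, if $B([0,t))$ and $B((t,1])$ are disjoint. We study the set of \emph{local cut times}
\[
\mathcal C=\{t:\ B([t-r,t))\cap B((t,t+r])=\emptyset\text{ for some }r>0\}.
\]
By self-similarity and stationarity of the increments, cut times on $[0,1]$ exist with positive probability if and only if $\PP(\mathcal C\neq\emptyset)>0$.

For $H=1/2$ it is known in which dimensions cut points exist. There are none for $d=1$, by Dvoretzky, Erd\H{o}s and Kakutani \cite{DEK}, and Burdzy \cite{Bu} proved that they exist for every $d\ge2$. He deduced that the planar Brownian trace is not homeomorphic to the Sierpi\'nski carpet, contrary to a conjecture of Mandelbrot. Lawler \cite{La96} expressed the dimension of the cut times through an intersection exponent, which Lawler, Schramm and Werner \cite{LSW} computed in the plane. These results depend on the Markov property.

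For general $H$, Talagrand \cite{Ta} showed that $B$ has no $k$-multiple points when $(k-1)Hd\ge k$. In particular every time is a cut time if $Hd\ge2$. If $Hd<2$, self-intersections occur, and their local times were studied by Rosen \cite{Ro} and by Hu and Nualart \cite{HN}. For two independent motions see Nualart and Ortiz-Latorre \cite{NO} and Wu and Xiao \cite{WX}. Other exceptional times of $B$, such as slow points, have been treated recently, see Khoshnevisan and Lee \cite{KL}. We have found no result in the literature on the existence of cut points when $Hd<2$ and $H\ne1/2$.

Our purpose is to answer Burdzy's question for the fractional Brownian motion in high dimensions. The answer is governed by the parameter
\[
\kappa=\frac{2^{d/2}\,(2-Hd)}{2\sqrt{\pi d}}.
\]

\begin{theorem}\label{main}
For every $\delta\in(0,1)$ there is $d_0$ such that the following holds when $d\ge d_0$ and $Hd<2$.
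\begin{enumerate}
\item[$(i)$] If $\kappa\le1-\delta$, then almost surely $\mathcal C$ is dense and
\[
|\dim_{\mathrm H}\mathcal C-(1-\kappa)|\le\delta .
\]
\item[$(ii)$] If $\kappa\ge1+\delta$, then almost surely $\mathcal C=\emptyset$.
\end{enumerate}
Moreover, there is an absolute constant $H_0>0$ such that, in every dimension, $\mathcal C=\emptyset$ almost surely if $H\le H_0$ and $Hd\le3/2$.
\end{theorem}

Thus cut points survive only in an exponentially small neighborhood of the critical value $Hd=2$. They can be absent although the path is transient and has no triple points, which never happens for the Brownian motion. The last statement shows that Burdzy's theorem also fails in the plane when $H$ is small. The theorem does not give the exact threshold in a fixed dimension.

Just above the threshold we can identify the trace up to homeomorphism.

\begin{theorem}\label{menger}
Let $1<\kappa_1<\kappa_2$. If $d$ is large enough and $\kappa_1\le\kappa\le\kappa_2$, then $B([0,1])$ is almost surely homeomorphic to the Menger universal curve.
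\end{theorem}

Both results come from a limit theorem for the set of \emph{loops}
\[
L=\{(s,t)\in\Delta:\ B_s=B_t\},\qquad \Delta=\{(s,t):\ s<t\}.
\]
Let $\nu$ be the measure $(t-s)^{-2}\,ds\,dt$ on $\Delta$.

\begin{theorem}\label{poisson}
Suppose that $Hd<2$, $d\to\infty$ and $\kappa\to\kappa_0\in[0,\infty)$. Then, for every compact set $K\subset\Delta$ with $\nu(\partial K)=0$,
\[
\PP(L\cap K=\emptyset)\longrightarrow e^{-\kappa_0\nu(K)}.
\]
\end{theorem}

By inclusion--exclusion, the indicators of finitely many such events converge jointly to those of a Poisson process with intensity $\kappa_0\nu$. The intervals $(s,t)$ of this process are the random cutouts of Mandelbrot \cite{Ma}, for which $\kappa_0=1$ is known to be the covering threshold, see also \cite{Sh,FFS}. Theorem \ref{poisson} concerns finitely many scales. We pass to all scales with the form of the Brascamp--Lieb inequality given by Chen, Dafnis and Paouris \cite{CDP} and a Peierls argument.

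Theorem \ref{poisson} is based on Lemma \ref{moments}, which evaluates the moments of the self-intersection local time. As in \cite{NO}, these are integrals of a negative power of a covariance determinant, and we bound the determinant of a sum of two covariance matrices by the determinants of the summands. To go from the local time to intersection probabilities we control its lower tail near a given intersection. This follows the idea of Lawler's estimates for four-dimensional random walks \cite{La91} and of the size-biasing approach to critical branching processes \cite{LPP}.

Section 2 contains the proof of Theorem \ref{poisson}, and Section 3 those of Theorems \ref{main} and \ref{menger}. The Gaussian estimates and the moment computation are collected in the Appendix, which does not depend on the results of these sections.

\section{Self-Intersections of $B$, Case $Hd<2$}

Set
\[
\eps=2-Hd,\qquad m=1/\kappa .
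\]
We argue along sequences of parameters $(H,d)$ with $H\to0$ and $Hd<2$. All statements are claimed \emph{eventually}, that is, for all but finitely many terms of the sequence. The constants $c,C$, and those in $O(\cdot)$, do not depend on $(H,d)$. They may depend on fixed sets, on the order $n$ of a moment, and on a bound for $\kappa$ when one is assumed. A sequence is \emph{near-critical} if $d\to\infty$ and $\eps\le d^{-3}$. This is the case if $d\to\infty$ and $\kappa$ is bounded.

A \emph{box} is a compact rectangle $I\times J\subset\Delta$. Boxes $I_i\times J_i$, $1\le i\le n$, are \emph{separated} if $\bigcup_iI_i$ and $\bigcup_iJ_i$ are disjoint. We write $S_M=[-M,-1]\times[1,M]$. For $z=(s,t)\in\Delta$ put $X_z=B_t-B_s$ and $X^1_z=\beta_t-\beta_s$, and let
\[
D(z_1,\dots,z_n)=\det\Cov(X^1_{z_1},\dots,X^1_{z_n}).
\]

Let $p_\eta$ be the centered Gaussian density on $\R^d$ with covariance $\eta\,\mathrm{Id}$, and let $\alpha_\eta(dz)=(2\pi)^{d/2}p_\eta(X_z)\,dz$. A Gaussian integration gives
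\[
\E\prod_{i=1}^n\alpha_{\eta_i}(R_i)=\int_{R_1\times\dots\times R_n}\det\left(\Cov(X^1_{z_1},\dots,X^1_{z_n})+\mathrm{diag}(\eta_i)\right)^{-d/2}dz .
\]
The integrand increases to $D^{-d/2}$ as the $\eta_i$ decrease to $0$. By Lemma \ref{det}, $D^{-d/2}$ is integrable on $R^n$ for every box $R$. Hence, as in \cite{NO}, $\int f\,d\alpha_\eta$ converges in $L^n(\Omega)$ for every bounded $f$ with compact support in $\Delta$. The limits define a random measure $\alpha$, carried by $L$, such that
\begin{equation}\label{mom}
\E\,\alpha(dz)=(t-s)^{-Hd}dz,\qquad
\E\prod_{i=1}^n\alpha(R_i)=\int_{R_1\times\dots\times R_n}D^{-d/2}\,dz .
\end{equation}
The case $n=2$ shows that $\alpha$ has no atoms. The variable $\alpha(R)$ is a function of $\{X_z,\ z\in R\}$.

We must show that a loop is unlikely to occur without a substantial amount of local time. Put $r(x)=e^{-x/\eps}$ and, for $j\ge1$,
\begin{equation}\label{Q}
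Q_j(z)=\{z+(u,v):\ |u|,|v|\in[r(10j+9),\,r(10j)]\}.
\end{equation}
Let
\begin{equation}\label{W}
W=\sum_le^{-\xi_l}\mathbf e_l ,
\end{equation}
where the $\xi_l$ form a Poisson process of rate $2$ on $[10,19]$ and the $\mathbf e_l$ are independent standard exponential variables. Then $\PP(W=0)=e^{-18}$, so we can fix $\theta>0$ with $\PP(W\le\theta e^{-10})<e^{-17}$. Define
\[
E_{i,k}(z)=\{\alpha(Q_j(z))\le\theta me^{-10j}\text{ for all }i\le j\le k\}.
\]

\begin{lemma}\label{palm}
Suppose that $d\to\infty$ and $\kappa$ is bounded, and let $R$ be a box. Eventually, for all $z=(s,t)\in R$ and $1\le i\le k$,
\[
\PP(E_{i,k}(z),\,X_z\in dx)\le\frac{e^{-15(k-i+1)}}{(2\pi)^{d/2}(t-s)^{Hd}}\,
\exp\left(\frac{32|x|^2}{r(10k+9)^{2H}}\right)dx .
\]
\end{lemma}

\begin{proof}
Let $\PP^z$ be the law of $B$ conditioned on $X_z=0$. Let $\mathcal G$ be the $\sigma$-field generated by the $X_{z'}$ with $z'\in Q_i(z)\cup\dots\cup Q_k(z)$, and let $Y=\E[X_z\mid\mathcal G]$. The vector $X_z-Y$ is independent of $\mathcal G$ and has covariance $\tau^2\mathrm{Id}$. By Lemma \ref{corr}$(b)$, applied at the point $t$,
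\begin{equation}\label{tau}
\tau^2\ge r(10k+9)^{2H}/4 .
\end{equation}
On $\mathcal G$, the measure $\PP^z$ has the bounded density $(2\pi)^{d/2}(t-s)^{Hd}p_{\tau^2}(Y)$ with respect to $\PP$. So $\alpha(Q_j(z))$ is well defined under $\PP^z$, and the argument for (\ref{mom}) gives
\begin{equation}\label{palmmom}
\E^z[\alpha(Q_j(z))^n]=\int_{Q_j(z)^n}\left(\frac{D(z,z_1,\dots,z_n)}{D(z)}\right)^{-d/2}dz_1\cdots dz_n .
\end{equation}

Let $V_j^s$ be the span of the variables $\beta_{s+u}-\beta_s$ with $|u|\in[r(10j+9),r(10j)]$, and define $V_j^t$ likewise. If $z'\in Q_j(z)$, then $X^1_{z'}-X^1_z\in V^s_j+V^t_j$. Put $\vartheta=e^{-H/\eps}$. Since $\eps$ is exponentially small in $d$, we have $d\vartheta\to0$. By Lemma \ref{corr}$(c)$, correlations between $V^s_j$ and $V^s_l$ are at most $C\vartheta^{|j-l|}$. Correlations between $\sum_jV^s_j$ and $\sum_jV^t_j+\R X^1_z$ are at most $C\vartheta$. The same holds with $s$ and $t$ exchanged. Therefore, for finite sums with $U_j\in V^s_j$ and $U_j'\in V^t_j$,
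\begin{equation}\label{almostind}
\Var\Big(\sum_j(U_j+U'_j)\,\Big|\,X^1_z\Big)=(1+O(\vartheta))\sum_j(\Var\,U_j+\Var\,U'_j).
\end{equation}

The ratio in (\ref{palmmom}) is the determinant of a conditional covariance matrix. By (\ref{almostind}) it equals $1+O(\vartheta)$ times a function of $z_1-z,\dots,z_n-z$ alone, which is homogeneous of degree $2Hn$. By scaling,
\[
\E^z[\alpha(Q_j(z))^n]=(1+o(1))\,e^{-10(j-1)n}\gamma_n
\]
uniformly in $j$ and in $z\in R\cup S_2$, where $\gamma_n$ depends on neither $j$ nor $z$. Take $j=1$, multiply by $D(z)^{-d/2}$ and integrate over $S_2$. As $m$ is bounded below, Lemma \ref{moments}$(b)$ yields $\gamma_n=m^n(\E W^n+o(1))$.

The law of $W$ is determined by its moments. Hence, under $\PP^z$, the variable $e^{10(j-1)}\alpha(Q_j(z))/m$ converges in law to $W$, however $j$ and $z\in R$ vary along the sequence. So eventually
\[
\PP^z\left(\alpha(Q_j(z))\le\theta me^{-10j}\right)\le e^{-17}\quad\text{for all }j\ge1,\ z\in R.
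\]
By (\ref{almostind}), Lemma \ref{BL} applies under $\PP^z$ with $p=17/16$. Writing $E=E_{i,k}(z)$, we get $\PP^z(E)\le e^{-16(k-i+1)}$.

Finally, the density to be estimated is
\[
\E[1_E\,p_{\tau^2}(x-Y)]\le(2\pi)^{-d/2}(t-s)^{-Hd}\,\E^z\big[1_E\,e^{\langle x,Y\rangle/\tau^2}\big].
\]
Under $\PP^z$ the vector $Y$ is centered Gaussian with covariance at most $\tau^2\mathrm{Id}$. H\"older's inequality with exponents $16/15$ and $16$ bounds the last expectation by $\PP^z(E)^{15/16}e^{8|x|^2/\tau^2}$. It remains to use (\ref{tau}).
\end{proof}

\begin{proposition}\label{small}
Suppose that $d\to\infty$ and $\kappa$ is bounded, and let $R$ be a box. Eventually:
\begin{enumerate}
\item[$(a)$] the support of $\alpha$ is almost surely equal to $L$;
\item[$(b)$] $\PP(0<\alpha(R)\le a)\le Ca^{1/2}m^{-3/2}$ for all $a>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(a)$ Countably many translated and dilated copies of the interior of $S_2$ cover $\Delta$, so it is enough to consider loops in this interior. Fix $(H,d)$ for which Lemma \ref{palm} holds on $S_2$. Put $H'=H-\eps/(6d)$, so that $2-H'd=7\eps/6$ and $12H'>11H$. Put $\eta_k=r(12k)$. Let $A_{i,k}$ be the event that some $z\in S_2\cap\eta_k\mathbb Z^2$ satisfies both $|X_z|\le\eta_k^{H'}$ and $E_{i,k}(z)$.

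The paths are H\"older continuous of every order less than $H$. So, if $\alpha$ vanishes near a loop in the interior of $S_2$, there is an $i$ such that $A_{i,k}$ occurs for all large $k$. For large $k$ we have $\eta_k^{H'}\le r(10k+9)^H$, and Lemma \ref{palm} gives
\[
\PP(A_{i,k})\le C_{i,d}\,\eta_k^{H'd-2}e^{-15k}=C_{i,d}\,e^{-k}.
\]
This tends to zero as $k\to\infty$, which proves $(a)$.

$(b)$ Let $k\in\mathbb Z$ be the largest integer with $a\le\theta me^{-10k}$. For $z$ in the interior of $R$, let $i(z)$ be the least $i\ge1$ with $r(10i)\le\mathrm{dist}(z,\partial R)$. If $k\ge i(z)$, then $\{\alpha(R)\le a\}\subset E_{i(z),k}(z)$, and Lemma \ref{palm} gives
\[
\limsup_{\eta\downarrow0}\,(2\pi)^{d/2}\,\E[p_\eta(X_z);\,\alpha(R)\le a]\le Ce^{-15(k-i(z)+1)}.
\]
The expression under the limit never exceeds $(t-s)^{-Hd}$, so this also holds if $k<i(z)$. The set $\{i(z)>j\}$ has area at most $Ce^{-10j/\eps}$, whence $\int_Re^{15i(z)}dz\le C$. By the reverse Fatou lemma,
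\[
\E[\alpha(R);\,\alpha(R)\le a]=\lim_{\eta\downarrow0}\E[\alpha_\eta(R);\,\alpha(R)\le a]\le Ce^{-15k}\le C(a/m)^{3/2}.
\]
Thus $\PP(a/2<\alpha(R)\le a)\le Ca^{1/2}m^{-3/2}$. We conclude by summing this bound over $a,a/2,a/4,\dots$
\end{proof}

\begin{proof}[Proof of Theorem \ref{poisson}]
By Proposition \ref{small}$(a)$, we can approximate $K$ from inside and from outside. So it suffices to prove that
\begin{equation}\label{void}
\PP(\alpha(K)=0)\to e^{-\kappa_0\nu(K)}
\end{equation}
when $K$ is a finite union of boxes. If $\kappa_0=0$, then $m\to\infty$, and for every box $R$
\[
\PP(\alpha(R)>0)\le\PP(0<\alpha(R)\le m)+\E\alpha(R)/m\le C/m\to0 .
\]

Suppose that $\kappa_0>0$. Let $Z$ be the random measure that puts independent exponential masses of mean $1/\kappa_0$ at the points of a Poisson process with intensity $\kappa_0\nu$. We claim that $\E\alpha(K)^n\to\E Z(K)^n$ for every $n$.

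Cut $K$ into boxes of diameter at most $\eta$ and expand the $n$-th power. For separated boxes, (\ref{mom}) and Lemma \ref{moments}$(a)$ say exactly that $\E\prod\alpha(R_i)\to\E\prod Z(R_i)$. By Minkowski's inequality, they also show that each moment of $\alpha(K)$ is bounded. The terms which are not separated contribute at most
\[
n^2\,\E[U_\eta\,\alpha(K)^{n-2}]\le n^2\,(\E U_\eta)^{1/2}\left(\E\alpha(K)^{2n-2}\right)^{1/2},
\]
where $U_\eta=(\alpha\otimes\alpha)\{(z,z')\in K^2:\ |t-s'|\le2\eta\}\le\alpha(K)^2$.

Let $\eta$ be small, take a pair $z=(s,t)$, $z'=(s',t')$ in this set, and put $y=|t-s'|^{2H}$. All other distances between the four times are bounded above and below, so $D(z,z')=1-(1-y)^2/4+O(H)$. Since
\[
-\log\left(1-\tfrac14(1-y)^2\right)\le\tfrac13(1-y)^2\le\tfrac13\log(1/y),
\]
we get $D(z,z')^{-d/2}\le C|t-s'|^{-2/3}$, and so $\E U_\eta\le C\eta^{1/3}$. The corresponding terms for $Z$ also vanish as $\eta\downarrow0$, because $Z\otimes Z$ gives no mass to $\{t=s'\}$. This proves the claim.

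Hence $\alpha(K)$ converges in law to $Z(K)$. Proposition \ref{small}$(b)$, applied to each box of $K$, gives $\PP(0<\alpha(K)\le a)\le Ca^{1/2}$. Therefore $\PP(\alpha(K)=0)$ converges to $\PP(Z(K)=0)$, which is (\ref{void}).
\end{proof}

\section{Cut Times and the Trace of $B$}

Lemmas \ref{BL} and \ref{corr}$(a)$ have the following consequence. If the events $E_1,\dots,E_k$ depend on the increments of $B$ in $k$ disjoint intervals, then
\begin{equation}\label{half}
\PP(E_1\cap\dots\cap E_k)\le\prod_{j=1}^k\PP(E_j)^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: upper bounds.} Fix $M\ge2$ and $G\ge4$, and put $q_M=\PP(L\cap S_M=\emptyset)$. Let $\mathcal C_r$ be the set of local cut times with a given radius $r$. Suppose that an interval of length $\eta<r$ and center $a$ meets $\mathcal C_r$. Then $L$ avoids the boxes
\[
(a,a)+\eta(MG)^jS_M,\qquad j\ge0,\quad \eta M(MG)^j\le r/2 .
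\]
By the second part of Lemma \ref{corr}$(c)$, the spaces spanned by the $X^1_z$ over the $j$-th and the $l$-th box have correlations at most $CG^{-|j-l|/2}$, with $C$ absolute. So Lemma \ref{BL} applies with $p=1+CG^{-1/2}$. It follows that, for fixed $(H,d)$, the interval meets $\mathcal C_r$ with probability at most a constant times $\eta^\zeta$, where
\[
\zeta=\frac{\log(1/q_M)}{(1+CG^{-1/2})\log(MG)}.
\]
Cover a bounded set by such intervals and let $\eta\downarrow0$. We find that, almost surely, $\mathcal C=\emptyset$ if $\zeta>1$, and $\dim_{\mathrm H}\mathcal C\le1-\zeta$ otherwise.

Suppose that $d\to\infty$ and $\kappa\to\kappa_0<\infty$. We have $\nu(S_M)=\log\frac{(M+1)^2}{4M}$, so Theorem \ref{poisson} gives $\lim q_M\le(M/4)^{-\kappa_0}$. Given $\delta'>0$, we choose $G$ and then $M$ large, and obtain
\begin{equation}\label{zeta}
\zeta\ge\kappa_0-\delta'\quad\text{eventually.}
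\end{equation}

Suppose instead that the sequence is near-critical with $\kappa\to\infty$, or that $H\to0$ with $\eps>d^{-3}$. Then $\Var\,\alpha(S_2)\to0$, by Lemma \ref{moments}$(a)$ in the first case and by Lemma \ref{variance} in the second. Since $\E\alpha(S_2)\ge1/16$, Chebyshev's inequality gives $q_2\to0$. Hence $\zeta\to\infty$ for $M=2$, and eventually $\mathcal C=\emptyset$ almost surely.

\emph{Step 2: estimates on two generations.} Suppose that $d\to\infty$ and $\kappa\to\kappa_0<1$. Let $M$ be a large multiple of $4$. Divide a closed interval $I$ of length $\ell$ into $M$ equal closed intervals, numbered from $1$ to $M$. The \emph{children} of $I$ are those whose number is $2$ modulo $4$. Write $3J$ for the interval concentric with $J$ and three times as long. The intervals $3J$, for $J$ a child of $I$, are disjoint and contained in $I$.

Call a child $J$ \emph{free} if there is no loop $(s,t)$ with
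\begin{equation}\label{free}
\ell/M\le t-s\le\ell\quad\text{and}\quad[s,t]\cap J\ne\emptyset .
\end{equation}
Call $I$ \emph{rich} if it has at least $n_0=M^{1-\kappa_0}/(8e)$ free children.

For the moment, replace $L$ by a Poisson process with intensity $\kappa_0\nu$. The set (\ref{free}) has $\nu$-measure $\log M+1-1/M$, so a child is free with probability $\pi_0\ge M^{-\kappa_0}/e$. For two children at distance $h\ell$, the sets (\ref{free}) overlap in measure at most $\log(1/h)$, so both are free with probability at most $\pi_0^2h^{-\kappa_0}$. As $\kappa_0<1$, the number $N$ of free children satisfies $\E N\ge2n_0$ and $\E N^2\le C(\E N)^2$, with $C$ independent of $M$. By the Paley--Zygmund inequality, $I$ is rich with probability at least some $c_0>0$ independent of $M$.

Put $b=\lfloor c_0n_0/2\rfloor$. Call $I$ \emph{defective} if it is rich but has at most $b$ children which are both free and rich. For the Poisson process, the children are rich independently of each other and of the set of free children. By Chernoff's bound, $I$ is defective with probability at most $e^{-c_0n_0/8}$. Put $q=2e^{-c_0n_0/8}$ and, given $\delta'>0$, fix $M$ so large that
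\[
\sum_{k\ge1}\left(4M^2\sqrt q\right)^k\le\frac{c_0}4,\qquad b\ge2,\qquad\frac{\log b}{\log M}\ge1-\kappa_0-\delta' .
\]

We now return to $L$. The events above are determined by which of finitely many compact sets meet $L$. By Theorem \ref{poisson} and scaling, eventually every interval $I$ satisfies
\[
\PP(I\text{ is rich})\ge c_0/2,\qquad\PP(I\text{ is defective})\le q .
\]
Both events depend only on the increments of $B$ in $3I$.

\emph{Step 3: construction of cut times.} Say that $I$ is $0$-fertile if it is rich. Say that it is $(n+1)$-fertile if it is rich and has at least $b$ free $n$-fertile children. These conditions become stronger as $n$ grows. Call $I$ \emph{fertile} if it satisfies all of them.

A rich interval which is neither $(n+1)$-fertile nor defective has two rich children which are not $n$-fertile. By induction, a rich interval which is not fertile is the root of a finite tree of intervals in which every vertex has zero or two children and every leaf is defective. There are at most $(4M^2)^k$ possible trees with $k$ leaves. In each tree the intervals $3J$, for $J$ a leaf, are disjoint. By (\ref{half}), all $k$ leaves are defective with probability at most $q^{k/2}$. Hence
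\[
\PP(I\text{ is fertile})\ge c_0/2-c_0/4=c_0/4 .
\]
Applying (\ref{half}) to many intervals with disjoint triples, we see that almost surely every open interval contains a fertile one.

A fertile interval has at least $b$ free fertile children. Iterating, we obtain in it a Cantor set with $b$ pieces of ratio $1/M$ at each step. By the mass distribution principle, its dimension is at least $\log b/\log M$. By (\ref{free}), no loop of length at most $\ell$ covers a point of this set, so the set is contained in $\mathcal C$. Thus, eventually, $\mathcal C$ is almost surely dense and $\dim_{\mathrm H}\mathcal C\ge1-\kappa_0-\delta'$.

\emph{Step 4: conclusion.} If $(i)$ failed for arbitrarily large $d$, it would fail along a sequence with $\kappa\to\kappa_0\le1-\delta$. This contradicts Step 3 and (\ref{zeta}). If $(ii)$ failed for arbitrarily large $d$, it would fail along a sequence of one of three kinds: $\kappa\to\kappa_0\in(1,\infty)$, near-critical with $\kappa\to\infty$, or $\eps>d^{-3}$. Step 1 excludes all three. The last statement follows in the same way, since $H\to0$ and $Hd\le3/2$ imply $\eps>d^{-3}$.
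\end{proof}

\begin{proof}[Proof of Theorem \ref{menger}]
It suffices to prove the statement eventually along a sequence with $d\to\infty$ and $\kappa\to\kappa_0\in(1,\infty)$. The set $\mathcal X=B([0,1])$ is a locally connected continuum. By Anderson's theorem \cite{An}, such a continuum is the Menger curve if it has topological dimension one, no point disconnects a connected open subset, and no nonempty open subset embeds in the plane. Since $Hd>3/2$, there are almost surely no triple points \cite{Ta}. Since $Hd>1$, the usual covering argument shows that $B_0$ and $B_1$ are visited only once.

\emph{Dimension.} For $H'<H$, the expected number of points of $\eta\mathbb Z^2$ in a box with $|X_z|\le\eta^{H'}$ is at most a constant times $\eta^{H'd-2}$. Hence $\dim_{\mathrm H}L\le\eps<1$, and compact subsets of $L$ are zero-dimensional. The map $(s,t)\mapsto B_s$ is injective on $L$. So the double points of $B$ on $[0,1]$ form a countable union of zero-dimensional compact sets, and therefore a zero-dimensional set. The rest of $\mathcal X$ is homeomorphic to its preimage in $[0,1]$, which contains no interval because $\mathcal C=\emptyset$. A union of two zero-dimensional sets has dimension at most one. See \cite{HW} for these facts of dimension theory.

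\emph{No local separation.} Let $x\in\mathcal X$, and let $F$ be its preimage in $[0,1]$, which has one or two points. The images of the $r$-neighborhoods of $F$ form a basis of neighborhoods of $x$ in $\mathcal X$. It is enough to show that, for small $r$, they remain connected when $x$ is removed. This is clear if $F=\{0\}$ or $F=\{1\}$. Otherwise, for each $t\in F$, the connected sets $B([t-r,t))$ and $B((t,t+r])$ meet, because $\mathcal C=\emptyset$. If $F=\{s,t\}$ with $s<t$, we must also join the two strands. The measure $\alpha$ has no atoms and its support is $L$, so there are other loops arbitrarily close to $(s,t)$. As there are no triple points, these loops join the strands at points different from $x$.

\emph{Nonplanarity.} Take $15$ disjoint closed intervals in $[0,1]$, labeled by the vertices and the edges of the graph $K_{3,3}$. Consider the event that the images of two of these intervals meet exactly when their labels are an edge and one of its endpoints. By Theorem \ref{poisson}, this event eventually has positive probability. On this event the union of the $15$ images does not embed in the plane. Indeed, in the plane we could thicken them to connected open sets with the same intersection pattern and obtain a planar drawing of $K_{3,3}$; this obstruction is due to Sinden \cite{Si}. By scaling and (\ref{half}), almost surely every interval contains such a configuration. Every nonempty open subset of $\mathcal X$ contains the image of an interval, so it is not planar.
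\end{proof}

\section{Appendix}

We prove here the Gaussian estimates used above.

\begin{lemma}\label{BL}
Let $V_1,\dots,V_k$ be linear spaces of centered, jointly Gaussian variables such that
\[
\Var\Big(\sum_jU_j\Big)\le p\sum_j\Var\,U_j\quad\text{for all }U_j\in V_j .
\]
Take $d$ independent copies of the whole family, and let $E_j$ be an event determined by the copies of $V_j$. Then $\PP(E_1\cap\dots\cap E_k)\le\prod_j\PP(E_j)^{1/p}$.
\end{lemma}

\begin{proof}
Theorem 1$(i)$ of \cite{CDP} concerns centered, jointly Gaussian vectors $Y_1,\dots,Y_k$ with block covariance matrix $T=(T_{jl})$. It states that, if $T\le p\,\mathrm{diag}(T_{11},\dots,T_{kk})$, then $\E\prod f_j(Y_j)\le\prod(\E f_j(Y_j)^p)^{1/p}$ for all measurable $f_j\ge0$. This hypothesis is preserved by taking independent copies. Each $E_j$ can be approximated by events that depend on finitely many variables.
\end{proof}

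For a step function $\varphi$ with compact support, write $\beta(\varphi)=\int\varphi\,d\beta$ and $\|\varphi\|^2=\Var\,\beta(\varphi)$. By stationarity of the increments, the origin in the next lemma may be replaced by any point.

\begin{lemma}\label{corr}
Let $H\le1/4$ and $0<r\le\rho/2$. Let $\psi$ be a step function which is constant on $(-\rho,0)$ and on $(0,\rho)$, with a jump $a$ at $0$.
\begin{enumerate}
\item[$(a)$] If the $\varphi_j$ have disjoint supports, then $\|\sum\varphi_j\|^2\le2\sum\|\varphi_j\|^2$.
\item[$(b)$] $\|\psi\|^2\ge a^2\rho^{2H}/4$.
\item[$(c)$] If $\varphi$ vanishes outside $[-r,r]$, then the correlation of $\beta(\varphi)$ and $\beta(\psi)$ is at most $C(r/\rho)^H$ in absolute value. If $a=0$, it is at most $C(r/\rho)^{1/2}$. Here $C$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
With $k(x)=\frac12H(1-2H)|x|^{2H-2}$ we have the classical formula
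\[
\|\varphi\|^2=\iint(\varphi(x)-\varphi(y))^2\,k(x-y)\,dx\,dy ,
\]
which is checked on indicators of intervals and extended by polarization. For each $(x,y)$, at most two of the differences $\varphi_j(x)-\varphi_j(y)$ are nonzero. This gives $(a)$. For $(b)$,
\[
\|\psi\|^2\ge2a^2\int_0^\rho\int_{-\rho}^0k(x-y)\,dy\,dx=a^2\rho^{2H}(1-2^{2H-1}).
\]
For $(c)$, the Cauchy--Schwarz inequality gives
\[
\Cov(\beta(\varphi),\beta(\psi))^2\le2\|\varphi\|^2\int_{-r}^r\int_\R(\psi(x)-\psi(y))^2k(x-y)\,dy\,dx .
\]
If $|x|\le r$, $|x'|\le\rho$ and $|y|>\rho$, then $k(x-y)\le16k(x'-y)$. Averaging over $x'$ of the same sign as $x$, we see that the region $|y|>\rho$ contributes at most $16(r/\rho)\|\psi\|^2$ to the integral. The region $|y|<\rho$ contributes at most $a^2r^{2H}/2$, and this is at most $2(r/\rho)^{2H}\|\psi\|^2$ by $(b)$.
\end{proof}

For small $H$ the function $|t-s|^{2H}$ is close to an ultrametric, and we use this to bound $D$. The \emph{gaps} of a finite subset of $\R$ are the intervals between consecutive points. A gap of length $g$ has \emph{depth} $x=\log^+(1/g)$ and \emph{height} $e^{-2Hx}=(g\wedge1)^{2H}$. Let $y(a,a')$ be the largest height of a gap between the points $a$ and $a'$, with $y(a,a)=0$. For $h>0$, the relation $y(a,a')\le h$ is an equivalence relation, whose classes we call \emph{$h$-classes}.

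Let $z_i=(s_i,t_i)$, $1\le i\le n$, have distinct coordinates. Let $x_1\le\dots\le x_{n-1}$ be the depths of the gaps of $\{s_1,\dots,s_n\}$. Put $x_0=0$ and $y_k=e^{-2Hx_k}$, define $x_{ij}$ by $y(s_i,s_j)=e^{-2Hx_{ij}}$, and set
\[
w_k=\max\left\{2-\frac{y_k}{y_{k-1}},\ 1+\frac{1-y_k}{n+1}\right\}.
\]
Primes denote the same quantities for $\{t_1,\dots,t_n\}$. Let $\omega=\max_{i\ne j}|x_{ij}-x'_{ij}|$. The number of $h$-classes is $1+\#\{k\ge1:y_k>h\}$, and this shows that $|x_k-x'_k|\le\omega$.

Let $\varrho$ be the sum of the unit mass at $0$ and the Lebesgue measure on $(0,\infty)$. On pairs of nondecreasing sequences $x,x'$ consider the finite measure
\[
\Lambda=\prod_{k=1}^{n-1}e^{-\eps(x_k+x'_k)/2}\,(w_kw'_k)^{-d/4}\cosh\big(H(x_k-x'_k)\big)^{-d/(4n)}\varrho(dx_k)\,\varrho(dx'_k).
\]

\begin{lemma}\label{det}
Let $R_i=I_i\times J_i$, $1\le i\le n$, be boxes such that $\bigcup I_i$ and $\bigcup J_i$ are at distance at least $1$. For $H$ small, almost everywhere on $R_1\times\dots\times R_n$,
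\begin{equation}\label{detbound}
D\ge(1-CH)\cosh(H\omega)\prod_{k=1}^{n-1}(y_kw_k\,y'_kw'_k)^{1/2}.
\end{equation}
If also $Hd<2$, the image of the measure $\cosh(H\omega)^{d/4}D^{-d/2}dz$ under $z\mapsto(x,x')$ is at most $C\Lambda$. In particular, after a dilation of time, $D^{-d/2}$ is integrable over any product of separated boxes.
\end{lemma}

\begin{proof}
Define the matrices $A=(1-y(s_i,s_j))_{i,j}$ and $A'=(1-y(t_i,t_j))_{i,j}$.

\emph{Step 1.} We show that, as quadratic forms,
\begin{equation}\label{ultra}
\Cov(X^1_{z_1},\dots,X^1_{z_n})\ge(1-CH)\,\frac{A+A'}2 .
\end{equation}
Consider the set of all $2n$ times. Let its gaps, from left to right, have lengths $g_k$ and heights $h_k$. For coefficients $c_a$ with sum zero, write $\sum_ac_a\beta_a=\sum_kb_k\Delta_k$, where $\Delta_k$ is the increment of $\beta$ over the $k$-th gap. The variance of this sum is $-\frac12\sum c_ac_{a'}|a-a'|^{2H}$. We compare it with
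\[
\Phi=-\frac12\sum_{a,a'}c_ac_{a'}\,y(a,a')=\frac12\int_0^1\sum_{h\text{-classes }F}\Big(\sum_{a\in F}c_a\Big)^2dh .
\]
If $h<h_k$, then $b_k$ is a sum of at most $2n$ class sums. Hence $\Phi\ge b_k^2h_k/(4n)$ for every $k$.

Next, the coefficients of $b_kb_l$ in the two quadratic forms differ by at most $CH\min(h_k,h_l)$. To see this, note that a run of consecutive gaps of total length $u$ has largest height $u^{2H}(1+O(H))$. This settles the case $k=l$. Let $k\ne l$ and $g_k\le g_l$. Then $2\,\Cov(\Delta_k,\Delta_l)$ is the difference of two expressions $(u+g_k)^{2H}-u^{2H}$, where $u\ge0$ is the length of a run of gaps adjacent to the $k$-th. In $\Phi$, each power is replaced by the largest height of the corresponding run. If $u\ge2ng_k$, the replacement of the expression is zero, and the expression itself is at most $2Hg_k^{2H}$. If $u<2ng_k$, all terms are $O(h_k)$ and agree up to a relative error $O(H)$.

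It follows that the variance is $(1+O(H))\Phi$. Since $y(s_i,t_j)=1$ for all $i,j$, the form $\Phi$ restricted to linear combinations of the $X^1_{z_i}$ is $(A+A')/2$. This proves (\ref{ultra}).

\emph{Step 2.} We show that $\det A\ge\prod_ky_kw_k$. Relabel the points so that each one is as far as possible, for the distance $y(\cdot,\cdot)$, from the preceding ones. Then $s_{k+1}$ is at distance $y_k$ from $\{s_1,\dots,s_k\}$, and these $k$ points are at mutual distances at least $y_{k-1}$. The ratio of the leading principal minors of $A$ of orders $k+1$ and $k$ is the minimum of
\[
\int_0^1\sum_{h\text{-classes }F}\Big(\sum_{s_i\in F}c_i\Big)^2dh
\]
over $c_1,\dots,c_k$, where $c_{k+1}=1$ and $c_i=0$ for $i>k+1$. Put $v^2=\sum_{i\le k}c_i^2$. For $h<y_k$ the integrand equals $1+v^2$.

For $y_k\le h<y_{k-1}$, the point $s_{k+1}$ shares its class with exactly one earlier point $s_j$. So the integral is at least
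\[
y_k(1+c_j^2)+(y_{k-1}-y_k)(1+c_j)^2\ge y_k(2-y_k/y_{k-1}).
\]
Also, for every $h$, the sum over the class of $s_{k+1}$ is at least $1-\sqrt n\,v$. So the integral is at least
\[
y_k(1+v^2)+(1-y_k)(1-\sqrt n\,v)_+^2\ge y_k+\frac{y_k(1-y_k)}{n+1}.
\]
As $A_{11}=1$, this proves the bound for $A$. The same bound holds for $A'$.

\emph{Step 3.} If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $A^{-1}A'$, then
\[
\det\frac{A+A'}2=(\det A\,\det A')^{1/2}\prod_{i=1}^n\cosh\left(\tfrac12\log\lambda_i\right).
\]
Testing $A$ and $A'$ on the vectors $e_i-e_j$ shows that $\max_i|\log\lambda_i|\ge2H\omega$. This gives (\ref{detbound}).

Finally, $(1-CH)^{-d/2}\le C$ when $Hd<2$. The image of the Lebesgue measure under $z\mapsto(x,x')$ is at most $C\prod_ke^{-x_k-x'_k}\varrho(dx_k)\varrho(dx'_k)$. Since $y_k^{-d/4}e^{-x_k}=e^{-\eps x_k/2}$ and $|x_k-x'_k|\le\omega$, the second assertion follows.
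\end{proof}

\begin{lemma}\label{variance}
If $H\to0$ and $\eps>d^{-3}$, then $\Var\,\alpha(S_2)\to0$.
\end{lemma}

\begin{proof}
Take $n=2$ and fix $T>0$. On the region $x_1,x_1'\le T$, the correlation of $X^1_{z_1}$ and $X^1_{z_2}$ is $O(H)$. There
\[
D(z_1,z_2)^{-d/2}=(1+O(H^2d))\,D(z_1)^{-d/2}D(z_2)^{-d/2},
\]
so this region contributes at most $(\E\alpha(S_2))^2+o(1)$ to $\E\alpha(S_2)^2$.

By Lemma \ref{det}, the rest contributes at most $C\int f\,d\varrho\int_T^\infty f\,dx$, where
\[
f(x)=e^{-\eps x/2}\left(2-e^{-2Hx}\right)^{-d/4}.
\]
If $\eps\ge1$, then $f(x)\le e^{-x/2}$. If $\eps<1$, then $Hd>1$, so $d$ is large and $f(x)\le e^{-cx}+e^{-cd}e^{-\eps x/2}$. The last term has integral at most $2d^3e^{-cd}$. In both cases $\limsup\Var\,\alpha(S_2)\le Ce^{-cT}$, and $T$ is arbitrary.
\end{proof}

\begin{lemma}\label{moments}
Along a near-critical sequence the following holds for every $n\ge1$.
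\begin{enumerate}
\item[$(a)$] If the boxes $R_1,\dots,R_n$ are separated, then
\[
\int_{R_1\times\dots\times R_n}D^{-d/2}dz=\sum_{\mathcal P}\prod_{F\in\mathcal P}|F|!\,m^{|F|-1}\,\nu\Big(\bigcap_{i\in F}R_i\Big)+o\left((1+m)^{n-1}\right),
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,n\}$.
\item[$(b)$] With $Q_1$ and $W$ as in $(\ref{Q})$ and $(\ref{W})$,
\[
\int_{S_2}\int_{Q_1(z)^n}D(z,z_1,\dots,z_n)^{-d/2}\,dz_1\cdots dz_n\,dz=\nu(S_2)\,m^n\,\E W^n+o\left((1+m)^n\right).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Here $Hd\to2$. A fixed dilation of time preserves $\nu$ and multiplies the integral in $(a)$ by $1+o(1)$. So we may assume that Lemma \ref{det} applies.

\emph{Step 1: negligible configurations.} Call an index $k$ \emph{coarse} if $x_k$ and $x'_k$ are at most $d^{1/4}$. Call it \emph{fine} if $x_k-x_{k-1}$ and $x'_k-x'_{k-1}$ are at least $d^2$. Otherwise call it \emph{intermediate}. We have
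\[
\int_\R\cosh(Hv)^{-d/(4n)}dv\le C\sqrt d .
\]
We bound the integral of the $k$-th factor of $\Lambda$ over $(x_k,x'_k)$, uniformly in the preceding variables.
\begin{itemize}
\item Where $k$ is coarse, it is at most $C\sqrt d$.
\item Where $k$ is fine, $w_k,w'_k\ge2-e^{-d}$. The integral is at most $C2^{-d/2}\sqrt d/\eps\le Cm$.
\item Where $k$ is intermediate, one of $x_k,x'_k$ is confined to an interval of length $d^2$. Also one of them exceeds $d^{1/4}$, so that $w_kw'_k\ge1+cd^{-3/4}$. The integral is at most $Cd^3\exp(-cd^{1/4})$.
\end{itemize}
We integrate in the order $k=n-1,\dots,1$. Note also that $\cosh(H\omega)^{-d/4}\le e^{-cd}$ if $\omega>d$. By Lemma \ref{det}, the configurations with an intermediate index or with $\omega>d$ contribute at most
\[
d^C\exp(-cd^{1/4})\,(1+m)^{n-1}=o\left((1+m)^{n-1}\right).
\]
Call the remaining configurations \emph{regular}.

\emph{Step 2: forests.} An \emph{increasing forest} is a map $p$ from a subset $N$ of $\{1,\dots,n\}$ into $\{1,\dots,n\}$ with $p(i)<i$. The labels outside $N$ are its roots. For $i\in N$ write
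\[
(u_i,v_i)=z_i-z_{p(i)},\qquad|u_i|=e^{-\sigma_i},\qquad|v_i|=e^{-\sigma'_i}.
\]
Let $G_p$ be the set of configurations such that:
\begin{enumerate}
\item[(1)] $|s_i-s_j|$ and $|t_i-t_j|$ are at least $\exp(-d^{1/4})$ for distinct roots $i,j$;
\item[(2)] $\sigma_i\ge d^2/2$ and $|\sigma_i-\sigma'_i|\le2d$ for $i\in N$;
\item[(3)] $|\sigma_i-\sigma_j|\ge d^2/2$ for distinct $i,j\in N$, and $\sigma_i>\sigma_{p(i)}$ whenever $p(i)\in N$.
\end{enumerate}

Every regular configuration lies in some $G_p$. Indeed, close the gaps of $\{s_1,\dots,s_n\}$ that have a fine index, one at a time, starting with the deepest. Each step merges two classes. Let $i$ be the larger and $p(i)$ the smaller of their least labels. Then $\sigma_i=x_{i\,p(i)}+O(1)$ and $\sigma'_i=x'_{i\,p(i)}+O(1)$, and $x_{i\,p(i)}$ is the depth of the gap just closed. This gives (2) and (3). For distinct roots we have $x_{ij}\le d^{1/4}$. Then $x'_{ij}\le d+d^{1/4}<d^2$, which forces $x'_{ij}\le d^{1/4}$. This gives (1).

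The sets $G_p$ are disjoint, because $p$ can be recovered from a configuration in $G_p$. Let $a_i=\min_{j<i}|s_j-s_i|$, with $a_1=\infty$. Then $i$ is a root if and only if $a_i\ge e^{-d^2/4}$. Otherwise $p(i)$ is the least $j$ with $|s_j-s_i|\le2a_i$.

\emph{Step 3: factorization on $G_p$.} Put $Y_i=X^1_{z_i}$ for a root $i$, and $Y_i=X^1_{z_i}-X^1_{z_{p(i)}}$ for $i\in N$. Then $D=\det\Cov(Y_1,\dots,Y_n)$, and
\[
\Var\,Y_i=|u_i|^{2H}+|v_i|^{2H}+O(|u_iv_i|),\qquad i\in N .
\]
Two increments of $\beta$ over intervals of lengths $g\le g'$ have covariance at most $g^{2H}$ in absolute value. By (2) and (3), the correlation of $Y_i$ and $Y_j$, $i\neq j$, is therefore $O(e^{-Hd^2/2})$ unless both are roots. For two roots it is $O(d^{-3/4})$, by (1). The correlation matrix thus has determinant $1+O(d^{-3/2})$. Hence, uniformly on $G_p$,
\[
D^{-d/2}=(1+o(1))\prod_{i\notin N}(t_i-s_i)^{-2}\prod_{i\in N}\left(|u_i|^{2H}+|v_i|^{2H}\right)^{-d/2}.
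\]

We integrate in the roots and the displacements $(u_i,v_i)$. The displacements tend to zero uniformly. So, up to a set of vanishing area, the root of a tree with vertex set $F$ ranges over $\bigcap_{i\in F}R_i$. For a displacement $(u,v)$, put $\sigma'=\sigma+\chi$ and sum over the four choices of signs. The measure $(|u|^{2H}+|v|^{2H})^{-d/2}du\,dv$ becomes
\[
4\cdot2^{-d/2}\,e^{-\eps\sigma}\,e^{-\eps\chi/2}\cosh(H\chi)^{-d/2}\,d\sigma\,d\chi .
\]
By Laplace's method,
\[
\int_{-2d}^{2d}e^{-\eps\chi/2}\cosh(H\chi)^{-d/2}d\chi\sim\frac{2\sqrt\pi}{H\sqrt d}\sim\sqrt{\pi d}.
\]
In the variable $\xi_i=\eps\sigma_i$, each $i\in N$ therefore carries the measure
\[
(1+o(1))\,2m\,e^{-\xi_i}d\xi_i .
\]
Since $\eps d^2\to0$, the only constraints that remain in the limit are $\xi_i>\xi_{p(i)}$, with $\xi=0$ at the roots.

\emph{Step 4: summation over forests.} Let $T_j(a)$ be the total weight of the increasing trees on $j$ given labels when the root has $\xi=a$. Removing the root, we get $T_1=1$ and
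\[
T_j(a)=\sum_{\mathcal P}\prod_{F\in\mathcal P}\int_a^\infty2me^{-\xi}\,T_{|F|}(\xi)\,d\xi ,
\]
where $\mathcal P$ runs over the partitions of the other $j-1$ labels. We claim that
\[
T_j(a)=j!\,(me^{-a})^{j-1}.
\]
By induction, each integral equals $2(|F|-1)!\,(me^{-a})^{|F|}$. Moreover, $\sum_{\mathcal P}\prod_F2(|F|-1)!$ is the sum of $2^{\#\text{cycles}}$ over the permutations of $j-1$ objects, which is $j!$. This proves the claim, and taking $a=0$ gives $(a)$.

For $(b)$, apply Steps 1--3 to $n+1$ points in a box slightly larger than $S_2$, and give $z$ the least label. Only forests with the single root $z$ contribute. On $G_p$, each coordinate of $z_i-z$ is comparable to that of the displacement of the child of the root from which $i$ descends. So, in the limit, the conditions $z_i\in Q_1(z)$ say that the children of the root have $\xi\in[10,19]$. The total weight is
\[
\sum_{\mathcal P}\prod_{F\in\mathcal P}\int_{10}^{19}2me^{-\xi}\,T_{|F|}(\xi)\,d\xi=m^n\sum_{\mathcal P}\prod_{F\in\mathcal P}2\,|F|!\int_{10}^{19}e^{-|F|\xi}d\xi .
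\]
This equals $m^n\E W^n$, because the $j$-th cumulant of $W$ is $2\,j!\int_{10}^{19}e^{-j\xi}d\xi$.
\end{proof}

\end{document}
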